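\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\What}{\widehat{W}}
\newcommand{\Mhat}{\widehat{M}}
\newcommand{\w}{\hat{w}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\Th}{{\rm Th}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\prodl}[1]{\sideset{}{^{#1}}\prod}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}

\begin{document}

\title{Modular Transformation of Affine Jack Polynomials\\ for All Simple Lie Algebras}
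\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the action of $SL_2(\Z)$ on the affine Jack polynomials of Etingof and Kirillov Jr.\ for every simple Lie algebra, every level and complex coupling constants.
The matrix of $S$ consists of special values of Macdonald polynomials, multiplied on both sides by explicit products of Gamma functions.
The proof uses a flat connection on theta functions built from elliptic Dunkl operators.
For positive couplings we deduce that the action is unitary, as Etingof and Kirillov Jr.\ conjectured, and we compute the norms.
\end{abstract}

\section{Introduction}

The normalized characters of an affine Lie algebra at a fixed level span a unitary representation of $SL_2(\Z)$, whose matrices are given by the Kac--Peterson formula \cite{Ka}.
P.~Etingof and A.~Kirillov Jr.\ \cite{EK} deformed these characters by a coupling constant $k$.
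The resulting affine Jack polynomials $J_\lambda$ are theta functions which solve a heat equation with an elliptic Calogero--Sutherland potential.
In \cite{EK} their span is shown to be invariant under the modular group, and the representation is conjectured to be unitary.

For $\mathfrak{sl}_N$ and integral $k$ the $J_\lambda$ are one point conformal blocks.
Kirillov Jr.\ \cite{Ki1,Ki2} used this to express the representation through Macdonald polynomials, in a basis which differs from $\{J_\lambda\}$ by undetermined scalars.
For $\mathfrak{sl}_2$ and integral $k$, Y.~Hara \cite[Section 4.3]{H} found the exact matrix from an integral formula; see also \cite{FSV}.
For other root systems, or for non-integral $k$, these methods do not apply.

In this paper we compute the exact matrix for all root systems, all levels $K$ and complex couplings, which may differ on long and short roots.
The answer (Theorem \ref{thm:main}) is
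\[
S_{\mu\lambda}=\frac{g^-_\mu\, g^+_\lambda}{\sqrt Z}\,
\frac{P_\mu(q^{-\lambda-\rho_k})}{P_\mu(q^{\rho_k})},
\qquad Z=\sum_\lambda g^+_\lambda g^-_\lambda .
\]
Here $P_\mu$ is a Macdonald polynomial and $g^\pm_\lambda$ are the finite products of Gamma functions in \eqref{eqn:g}.

Section \ref{sec:jack} contains the definitions and the results we quote.
In Section \ref{sec:conn} we add a second variable $y$ and realize $J_\lambda$ as the boundary value at $y=0$ of a horizontal section of a flat connection.
In Section \ref{sec:modular} we compute the monodromy in $y$.
It is diagonal along one cycle of the elliptic curve and is given by Macdonald operators along the other.
Since $S$ exchanges the cycles, this determines its matrix.
In Section \ref{sec:unitary} we prove unitarity for all positive couplings, give the norms, and work out examples.

The idea of finding $S$ from monodromy along two cycles is due to Verlinde \cite{V} and Moore and Seiberg \cite{MS}.
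The connection is made from the operators of Buchstaber, Felder and Veselov \cite{BFV}.
Other related work is discussed in Subsection \ref{subsec:relation}.

\section{Affine Jack polynomials}
\label{sec:jack}

\subsection{Root systems}

Let $R\subset\h_\R$ be the root system of a simple Lie algebra of rank $r$.
We identify $\h$ with $\h^*$ by the invariant form for which long roots have square length $2$, and write $z^2=(z,z)$.
Put $d_\alpha=\alpha^2/2$ and $\alpha^\vee=\alpha/d_\alpha$.
The symbols $W$, $P$, $Q$, $P^\vee$, $Q^\vee$, $P^+$, $Q^+$, $\alpha_i$, $h^\vee$ have their usual meaning.
Let $\theta$ be the highest root and $\theta_s$ the highest short root ($\theta_s=\theta$ if there is one root length).
We write $\mu\le\lambda$ for $\lambda-\mu\in Q^+$, and $\lambda^*=-w_0\lambda$.

Fix an integer $K\ge1$ and put $P^+_K=\{\lambda\in P^+\,|\,(\lambda,\theta)\le K\}$.
For a $W$-invariant function $k:R\to\C$ set
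\begin{gather*}
\rho_k=\frac12\sum_{\alpha>0}k_\alpha\alpha,\qquad
\bar k=\frac1{rh^\vee}\sum_{\alpha>0}k_\alpha\alpha^2,\qquad
\kappa=K+\bar kh^\vee,\qquad q^x=e^{2\pi ix/\kappa},
\\
\ell_\alpha=\frac{d_\alpha k_\alpha}{\kappa},\qquad
m_{\alpha,n}=\frac{(\rho_k,\alpha)+nd_\alpha}{\kappa}.
\end{gather*}
For constant $k$ we have $\bar k=k$.
By $W$-invariance $\sum_{\alpha>0}k_\alpha(\alpha,z)^2=\bar kh^\vee z^2$, and $z=\theta$ gives $\bar kh^\vee=(\rho_k,\theta)+k_\theta$.
The symbol $\prod^\lambda$ denotes the product over all pairs $(\alpha,n)$ with $\alpha>0$ and $0\le n<(\lambda,\alpha^\vee)$.

Suppose that $k>0$, that is, all $k_\alpha$ are real and positive. Then
\begin{equation}
d_\alpha k_\alpha\le(\rho_k,\alpha)\le\bar kh^\vee-d_\alpha k_\alpha\qquad(\alpha>0).
\label{eqn:ineq}
\end{equation}
The first inequality holds because the support of $\alpha$ contains a simple root of the same length.
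The second follows from $\alpha\le\theta$ if $\alpha$ is long.
If $\alpha$ is short, use $\alpha\le\theta_s$ and the first inequality for the short root $\theta-\theta_s$.
Thus $(\lambda+\rho_k)/\kappa$ lies in the open fundamental alcove of $W\ltimes Q^\vee$ for $\lambda\in P^+_K$, and
\begin{equation}
\text{the points } w(\lambda+\rho_k),\ w\in W,\ \lambda\in P^+_K,\text{ are distinct modulo }\kappa Q^\vee .
\label{eqn:distinct}
\end{equation}
Taking real parts, we see that \eqref{eqn:distinct} also holds for $\Re k>0$.

By an affine root we mean a function $a(v)=(\alpha^\vee,v)+n$ on $\h_\R$ with $\alpha\in R$, $n\in\Z$. We write $a=\alpha^\vee+n$.
The simple ones are $a_i=\alpha_i^\vee$ $(i\ge1)$ and $a_0=\alpha_0^\vee+1$, where $\alpha_0=-\theta_s$.
Let $s_i$ be the corresponding reflections and $A=\{v\,|\,a_i(v)>0,\ 0\le i\le r\}$ the alcove.
The group $\What=W\ltimes P$ acts on $\h_\R$, the translation by $\nu\in P$ being $t(\nu)$.
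Let $\Omega\subset\What$ be the stabilizer of $A$. Finally put
\[
m_a(\xi)=\frac{d_\alpha a(\xi)}{\kappa},\qquad
C_\alpha(m)=\frac{\sin\pi(m+\ell_\alpha)}{\sin\pi m},\qquad
c_\alpha(m)=\frac{\Gamma(m)}{\Gamma(m-\ell_\alpha)} .
\]
A subscript $i$ stands for $a_i$ or $\alpha_i$. Note that $m_{n-\alpha^\vee}(-\rho_k)=m_{\alpha,n}$.

\subsection{Affine Jack polynomials}

Let $\Im\tau>0$, $p=e^{2\pi i\tau}$ and $e^\nu=e^{2\pi i(\nu,z)}$.
For $y\in\h$ let $\Th(y,\tau)$ be the space of entire functions of $z\in\h$ such that
\[
f(z+\gamma)=f(z),\qquad
f(z+\tau\gamma)=e^{-2\pi i[K(\gamma,z)+K\tau\gamma^2/2+(\gamma,y)]}f(z)\qquad(\gamma\in Q^\vee).
\]
The orbit sums $\hat m_\mu=\sum_{\nu\in W\mu+KQ^\vee}p^{(\nu^2-\mu^2)/2K}e^\nu$, $\mu\in P^+_K$, form a basis of $\Th(0,\tau)^W$.

The functions $\eta,\vartheta,\zeta,\sigma$ and the identities we use for them are listed in Appendix \ref{appendix}.
Put $\zeta_\alpha=\zeta((\alpha,z))$, $\zeta'_\alpha=\zeta'((\alpha,z))$ and
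\[
\delta=\eta^{r\bar k}\prod_{\alpha>0}\Bigl(\frac{\vartheta((\alpha,z))}{\eta}\Bigr)^{k_\alpha},\qquad
n_k=r\bar k+2\sum_{\alpha>0}k_\alpha,\qquad
E_\lambda=\frac{(\lambda+\rho_k)^2}{2\kappa}-\frac{n_k}{24}.
\]
Conjugation by $\delta$ always means that each derivative $\partial$ is replaced by $\partial+\partial\log\delta$, while functions and reflections are left unchanged.
This preserves all relations between operators, because $d\log\delta$ is closed and $W$-invariant.
With $\partial_z^2$ the Laplacian in $z$, let
\[
\Mhat=\delta^{-1}\Bigl(4\pi i\kappa\,\partial_\tau-\partial_z^2-\sum_{\alpha>0}k_\alpha(k_\alpha-1)\alpha^2\zeta'_\alpha\Bigr)\delta .
\]
Let $V_K$ be the space of holomorphic solutions of $\Mhat J=0$ with $J(\cdot,\tau)\in\Th(0,\tau)^W$.

\begin{define}
The normalized affine Jack polynomial $J_\lambda$, $\lambda\in P^+_K$, is the solution of $\Mhat J_\lambda=0$ of the form
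\[
J_\lambda=p^{E_\lambda}\sum_{n\ge0}\ \sum_{\mu\in P^+_K,\ \mu\le\lambda+n\theta}u_{n,\mu}\,p^n\hat m_\mu,\qquad u_{0,\lambda}=1 .
\]
\end{define}

For constant $k$ this is the function $J_{\lambda,K}$ of \cite{EK,H}, with the variable dual to the level set to zero.
The next proposition is due to \cite{EK} for constant integral $k$.

\begin{prop}
\label{prop:J}
\begin{itemize}
\item[]
\item[(1)] For $\Re k\ge0$ the $J_\lambda$ exist, are unique and form a basis of $V_K$.
They are meromorphic in $k$ on $\kappa\ne0$, without poles on $\Re k\ge0$.
\item[(2)] Let $j=\frac r2(1-\bar k)+\frac1{2\kappa}\sum_{\alpha>0}k_\alpha(k_\alpha-1)\alpha^2$.
There is a matrix $S$, with the same regularity in $k$, such that
\begin{equation}
J_\mu\Bigl(\frac z\tau,-\frac1\tau\Bigr)=\Bigl(\frac\tau i\Bigr)^je^{\pi iKz^2/\tau}\sum_{\lambda\in P^+_K}S_{\mu\lambda}J_\lambda(z,\tau).
\label{eqn:Sdef}
\end{equation}
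It satisfies $(S^2)_{\mu\lambda}=\delta_{\mu,\lambda^*}$.
\end{itemize}
\end{prop}

\begin{proof}
(1) We use the case $y=0$ of Lemmas \ref{lem:flat} and \ref{lem:reg}, whose proofs are independent of this proposition.
By these lemmas, $\Mhat J=0$ reads $p\,\partial_p\mathbf c=B(p)\mathbf c$ in the basis $\hat m_\mu$, with $B$ holomorphic for $|p|<1$, $\kappa\ne0$.
The coefficients of $\Mhat$ expand in power series in $e^{-\alpha_1},\dots,e^{-\alpha_r},pe^\theta$.
Hence $\Mhat$ is triangular on the functions $p^E\hat m_\mu$, with diagonal entries $-8\pi^2\kappa(E-E_\mu)$.
If $\beta=\lambda+n\theta-\mu\in Q^+$, then
\begin{equation}
2\kappa(E_\lambda+n-E_\mu)=(\beta,\lambda+\mu+2\rho_k)+n\bigl(2K-(\lambda+\mu,\theta)+2k_\theta\bigr).
\label{eqn:gap}
\end{equation}
At $k=0$ this is nonnegative.
If it vanishes there, then $(\beta,\lambda)=(\beta,\mu)=0$ and $n(\lambda-\mu,\theta)=0$, so $\lambda=\mu$ and $nK=(\beta,\lambda)=0$.
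Thus \eqref{eqn:gap} has positive real part for $\Re k\ge0$ and $(n,\mu)\ne(0,\lambda)$, and the $u_{n,\mu}$ are determined recursively as rational functions of $k$.

For large $n$ the inverse of $E_\lambda+n-B(0)$ is $O(1/n)$, locally uniformly in $k$.
The usual majorant argument then gives convergence and the stated dependence on $k$.
The leading terms are unitriangular, so the $J_\lambda$ form a basis.

(2) The substitution $\psi\mapsto\tau^{-r/2}e^{-\pi i\kappa z^2/\tau}\psi(z/\tau,-1/\tau)$ commutes with $4\pi i\kappa\partial_\tau-\partial_z^2$ up to the factor $\tau^{-2}$.
By \eqref{eqn:Amod} the potential changes by a constant multiple of $1/\tau$.
This raises the weight from $r/2$ to $j+r\bar k/2$, and $\delta$ has weight $r\bar k/2$.
The same substitution with $K$ in place of $\kappa$ preserves theta functions of level $K$. This gives \eqref{eqn:Sdef}.
Applying it twice sends $J_\lambda(z,\tau)$ to $J_\lambda(-z,\tau)$, which is $J_{\lambda^*}(z,\tau)$ by uniqueness.
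\end{proof}

The coefficient of $p^{E_\lambda}$ in $J_\lambda$ is the monic Heckman--Opdam Jacobi polynomial $\mathcal P_\lambda(z)$. By \cite{O1},
\begin{equation}
\mathcal P_\lambda(0)=\prodl{\lambda}\frac{m_{\alpha,n}+\ell_\alpha}{m_{\alpha,n}} .
\label{eqn:eval}
\end{equation}

\subsection{Macdonald polynomials and hypergeometric functions}

For $F\in\C[P]$ let $F[\xi]=F(q^\xi)$ be the result of substituting $q^{(\nu,\xi)}$ for $e^\nu$.
The group $\What$ acts on $\C[P]$ by $(\w F)[\xi]=F[\w^{-1}\xi]$. The Demazure--Lusztig operators are
\begin{equation}
\mathbf T_i=e^{\pi i\ell_i}+C_i(m_i(\xi))\,(s_i-1),\qquad 0\le i\le r .
\label{eqn:DL}
\end{equation}
For $\nu\in P^+$ take a reduced expression $t(\nu)=\omega s_{i_l}\cdots s_{i_1}$ with $\omega\in\Omega$, and put $\mathbf Y^\nu=\omega\mathbf T_{i_l}\cdots\mathbf T_{i_1}$.
This extends to a representation of $P$.
Let $P_\mu$ be the monic Macdonald polynomial of the pair $(R,R)$ with parameters $q_\alpha=q^{d_\alpha}$, $t_\alpha=q^{d_\alpha k_\alpha}$.

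\begin{thm}[Cherednik \cite{C1}; see {\cite[Chapter 5]{M2}}]
\label{thm:mac}
Let $\Re k>0$ and $\lambda,\mu\in P^+_K$. Then
\[
F(\mathbf Y)P_\mu=F[-\mu-\rho_k]\,P_\mu\quad(F\in\C[P]^W),\qquad
P_\mu[\rho_k]=\prodl{\mu}C_\alpha(m_{\alpha,n})\ne0,
\]
and the matrix $M_{\mu\lambda}=P_\mu[-\lambda-\rho_k]/P_\mu[\rho_k]$ is symmetric.
\end{thm}

The references treat generic parameters.
The statements specialize to ours because $F(\mathbf Y)$ is triangular on orbit sums, every dominant weight below $\mu$ lies in $P^+_K$, and the joint eigenvalues are distinct by \eqref{eqn:distinct}.
The product is nonzero by \eqref{eqn:ineq}.
We have $P_\mu[-\xi]=P_{\mu^*}[\xi]$, and $P_\mu$ is unchanged when all parameters are inverted.
Hence $\overline{M_{\mu\lambda}}=M_{\mu^*\lambda}$ for $k>0$.

Now let $k>0$ and $\xi\in W(P^+_K+\rho_k)$. On the domain $\Im(\alpha_i^\vee,y)<0$ $(1\le i\le r)$ the operator
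\[
\partial_y^2-\sum_{\alpha>0}\ell_\alpha(\ell_\alpha+1)\frac{\pi^2(\alpha^\vee)^2}{\sin^2\pi(\alpha^\vee,y)}
\]
has an eigenfunction $\phi_\xi=q^{(\xi,y)}(1+\cdots)$, where the dots stand for a power series in the $e^{-2\pi i(\alpha_i^\vee,y)}$ without constant term \cite{HO}.
It is unique, since $(\xi-\kappa\gamma)^2>\xi^2$ for $0\ne\gamma\in Q^\vee$. Using principal branches, put
\[
\varpi(y)=\prod_{\alpha>0}\bigl(2\pi i(\alpha^\vee,y)\bigr)^{-\ell_\alpha}.
\]

\begin{thm}[Opdam \cite{O2}]
\label{thm:opdam}
As $y\to0$,
\[
\sum_{w\in W}\ \prod_{\alpha>0}\frac{c_\alpha((w\xi,\alpha)/\kappa)}{c_\alpha(-m_{\alpha,0})}\ \phi_{w\xi}(y)=\varpi(y)\,(1+O(y)).
\]
\end{thm}

This says that the hypergeometric function of $R^\vee$ with multiplicities $-\ell_\alpha$ and spectral parameter $\xi/\kappa$ equals $1$ at the origin.
The denominators are finite and nonzero by \eqref{eqn:ineq}.

\section{A flat connection via elliptic Dunkl operators}
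\label{sec:conn}

\subsection{Elliptic Dunkl operators}

Put $\sigma_\alpha=\sigma((\alpha,z),(\alpha^\vee,y))$, and let $\partial_1\sigma_\alpha$, $\partial_2\sigma_\alpha$ be the two partial derivatives of $\sigma$ at the same point.
In the following operators $s_\alpha$ acts on $z$ only:
\[
\D_h=\partial_{z,h}-\sum_{\alpha>0}k_\alpha(\alpha,h)\,\sigma_\alpha s_\alpha\quad(h\in\h),\qquad
H=\partial_z^2+\sum_{\alpha>0}k_\alpha\alpha^2\bigl(k_\alpha\zeta'_\alpha-\partial_1\sigma_\alpha\,s_\alpha\bigr).
\]
Sums over $h$ run over an orthonormal basis.
The next lemma is known \cite{BFV,Ch}; we include the short proof.

\begin{lem}
\label{lem:dunkl}
The $\D_h$ commute, and $\sum_h\D_h^2=H-\sum_{\alpha>0}k_\alpha^2\alpha^2\zeta'((\alpha^\vee,y))$.
\end{lem}

\begin{proof}
Terms with at most one reflection are checked directly, and the terms $(\sigma_\alpha s_\alpha)^2$ are given by \eqref{eqn:Aid}.
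It remains to show that for $w\ne1$
\[
\sum_{s_\alpha s_\beta=w}k_\alpha k_\beta B(\alpha,\beta)\,\sigma_\alpha\,\sigma((s_\alpha\beta,z),(\beta^\vee,y))=0,
\]
where $B$ is the inner product or a skew form.
The summand does not depend on the signs of $\alpha$ and $\beta$.
Along $(\alpha,z)\in\Z+n\tau$ only the terms $(\alpha,\beta)$ and $(\beta,s_\beta\alpha)$ have poles.
Apart from $k_\alpha k_\beta B$, both have residue $e^{-2\pi in(s_\beta\alpha^\vee,y)}\sigma_\beta$, and $B(\beta,s_\beta\alpha)=-B(\alpha,\beta)$.
So the sum is entire in $z$.
It is $Q^\vee$-periodic and is multiplied by $e^{-2\pi i(\gamma,y-wy)}$ under $z\mapsto z+\tau\gamma$.
For generic $y$ all its Fourier coefficients therefore vanish.
\end{proof}

Set
\[
D_h=\delta^{-1}\D_h\delta=\partial_{z,h}+\sum_{\alpha>0}k_\alpha(\alpha,h)(\zeta_\alpha-\sigma_\alpha s_\alpha),
\]
\[
\nabla_h=\kappa\,\partial_{y,h}-D_h,\qquad
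\calL=\delta^{-1}(4\pi i\kappa\,\partial_\tau-H)\delta .
\]
A \emph{section} is a holomorphic function $f(z,y,\tau)$, defined locally in $(y,\tau)$, with $f(\cdot,y,\tau)\in\Th(y,\tau)$.

\begin{lem}
\label{lem:flat}
The operators $\nabla_h$ and $\calL$ commute.
They map sections to sections away from the divisors $(\alpha^\vee,y)\in\Z+\tau\Z$.
The operator $\calL$ does so also near $y=0$, and at $y=0$ it coincides with $\Mhat$ on $W$-invariant functions.
\end{lem}

\begin{proof}
The expression $\partial_{y,h}\D_{h'}$ is symmetric in $h,h'$, so the $\nabla_h$ commute.
Lemma \ref{lem:dunkl} gives $[\D_h,H]=0$, and the heat equation in \eqref{eqn:Aid} gives $4\pi i\,\partial_\tau\D_h=\partial_{y,h}H$.
Hence $[\nabla_h,\calL]=0$.

For $\gamma\in P^\vee$ consider the shift $z\mapsto z+\gamma$ and the operator
\[
(\mathsf v_\gamma f)(z)=e^{2\pi i[K(\gamma,z)+K\tau\gamma^2/2+(\gamma,y)]}f(z+\tau\gamma).
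\]
They preserve sections, and act trivially on them if $\gamma\in Q^\vee$.
Up to a constant, $\delta\mathsf v_\gamma\delta^{-1}$ is given by the same formula with $\kappa$ in place of $K$.
It commutes with $\kappa\partial_{y,h}-\partial_{z,h}$, with $4\pi i\kappa\partial_\tau-\partial_z^2$ and with $\zeta'_\alpha$.
For a section $f$ we have $\mathsf v_{s_\alpha\gamma}f=\mathsf v_\gamma f$, so
\[
\mathsf v_\gamma s_\alpha f=e^{2\pi i(\alpha,\gamma)(\alpha^\vee,y)}s_\alpha\mathsf v_\gamma f .
\]
The exponential cancels the multiplier of $\sigma_\alpha$ and of $\partial_1\sigma_\alpha$.
Thus, on sections, $\nabla_h$ and $\calL$ commute with the $\mathsf v_\gamma$, and likewise with the shifts.
In particular $\nabla_hf$ and $\calL f$ have the required quasi-periodicity.

Near $z=0$ the operator $\zeta_\alpha-\sigma_\alpha s_\alpha$ is $(\alpha,z)^{-1}(1-s_\alpha)$ plus regular terms, and $\partial_\tau\log\delta$ is regular.
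So $\nabla_hf$ and, by Lemma \ref{lem:dunkl}, $\calL f$ have no pole on $(\alpha,z)=0$.
Every hyperplane $(\alpha,z)\in\Z+\tau\Z$ is a translate of this one by $P^\vee+\tau P^\vee$, so there are no poles in $z$ at all.
The last assertion follows from $\partial_1\sigma(a,0)=\zeta'(a)$.
\end{proof}

We call a section \emph{horizontal} if all $\nabla_h$ and $\calL$ annihilate it.
Define operators $X^\nu$ $(\nu\in P)$ and an action of $\What$ on sections by
\begin{gather*}
(X^\nu f)(z,y)=f(z,y+\nu),\qquad (w\cdot f)(z,y)=f(w^{-1}z,w^{-1}y),
\\
(t(\nu)\cdot f)(z,y)=e^{2\pi i(\nu,z)}\,e_\nu\,f(z,y+\tau\nu),\qquad
e_\xi=q^{(\xi,y)+\tau\xi^2/2}.
\end{gather*}
Setting $z=0$ gives an action on functions of $(y,\tau)$, for which $\w\cdot e_\xi=e_{\w\xi}$.

\begin{lem}
\label{lem:dual}
These operators preserve horizontal sections.
If $f$ is horizontal, then $\psi=\ev f:=\eta^{n_k}f(0,y,\tau)$ satisfies
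\begin{equation}
\frac{4\pi i}{\kappa}\,\partial_\tau\psi=\partial_y^2\psi+\sum_{\alpha>0}\ell_\alpha(\ell_\alpha+1)(\alpha^\vee)^2\,\zeta'((\alpha^\vee,y))\,\psi .
\label{eqn:dual}
\end{equation}
\end{lem}

\begin{proof}
If all $\nabla_hf$ vanish, then $\kappa^2\partial_y^2f=\sum_hD_h^2f-2\kappa\sum_{\alpha>0}k_\alpha\partial_2\sigma_\alpha s_\alpha f$.
By Lemma \ref{lem:dunkl}, the equation $\calL f=0$ is then equivalent to
\begin{equation}
\frac{4\pi i}{\kappa}(\partial_\tau+\partial_\tau\log\delta)f=\partial_y^2f+\sum_{\alpha>0}\ell_\alpha(\alpha^\vee)^2\bigl(\ell_\alpha\zeta'((\alpha^\vee,y))+\partial_2\sigma_\alpha\,s_\alpha\bigr)f .
\label{eqn:dual2}
\end{equation}
At $z=0$ we have $\partial_\tau\log\delta=n_k\partial_\tau\log\eta$ and $\partial_2\sigma_\alpha=\zeta'((\alpha^\vee,y))$. This gives \eqref{eqn:dual}.

Invariance under $X^\nu$ and $W$ is clear.
For $t(\nu)$, note that $e^{-\nu}s_\alpha e^\nu=e^{-(\nu,\alpha^\vee)\alpha}s_\alpha$.
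The factor here is the multiplier of $\sigma_\alpha$ and of $\partial_2\sigma_\alpha$ under $y\mapsto y+\tau\nu$.
Moreover $t(\nu)$ commutes with $\kappa\partial_{y,h}-\partial_{z,h}$ and with $4\pi i\kappa^{-1}\partial_\tau-\partial_y^2$.
So it preserves both $\nabla_hf=0$ and \eqref{eqn:dual2}.
\end{proof}

\subsection{Asymptotic solutions}

From here to the proof of Theorem \ref{thm:main} we assume that \emph{$k$ is real, positive and sufficiently small}.
Lemma \ref{lem:reg} holds for all $k$ with $\kappa\neq0$.

Write $y=u-\tau v$ with $u,v\in\h_\R$.
For an affine function $\beta(v)=(\gamma,v)+n$ with $\gamma\in Q^\vee$, $n\in\Z$, put $x^\beta=p^ne^{-2\pi i(\gamma,y)}$, so that $|x^\beta|=|p|^{\beta(v)}$.
Let $x_i=x^{a_i}$. If $\beta\ge0$ on $A$, then $x^\beta$ is a monomial in $x_0,\dots,x_r$ with nonnegative exponents; $p$ is an example.
The domain $U=\{(y,\tau)\,|\,v\in A\}$ is the universal cover of $\{0<|x_i|<1\}$ and meets no singular divisor.
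Let $\calM$ be the space of horizontal sections on $U$. Its dimension is $|P/KQ^\vee|$.

Let $A_K=\{v\,|\,(\alpha_i,v)>0\ (i\ge1),\ (\theta,v)<K\}$. Its closure is a union of closed alcoves. Put
\[
\What_K=\{\w\in\What\,|\,\w^{-1}A\subset A_K\},\qquad
\What_K(\lambda)=\What_K\cap W\,t(-\lambda^*),\qquad
\xi_{\w}=\w(-\rho_k).
\]
Then $\What_K$ is the disjoint union of the nonempty sets $\What_K(\lambda)$, $\lambda\in P^+_K$.
For $\w\in\What_K(\lambda)$ we have $\w(0)\in W\lambda$ and $\xi_{\w}\in W(\lambda+\rho_k)$.
By \eqref{eqn:distinct} the $\xi_{\w}$, $\w\in\What_K$, are distinct modulo $\kappa Q^\vee$.

\begin{lem}
\label{lem:alcove}
\begin{itemize}
\item[]
\item[(1)] The map $\w\mapsto\nu=\w(0)$ induces a bijection $\What_K\to P/KQ^\vee$.
For $0\ne\gamma\in Q^\vee$ the function $\beta_{\nu,\gamma}(v)=(\nu-v,\gamma)+K\gamma^2/2$ is positive on $A$.
\item[(2)] Let $\w\in\What_K$ and $m=m_i(\xi_{\w})$.
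If $s_i\w\in\What_K$, then $\ell_i<|m|<1-\ell_i$.
Otherwise $m$ is $-\ell_i$ or $1-\ell_i$, so that $C_i(m)=0$, and $s_i\w(0)\equiv\w(0)$ modulo $KQ^\vee$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The element $t(\nu)w$ lies in $\What_K$ if and only if $A-\nu\subset wA_K$.
The closure of $WA_K$ is the Voronoi cell of $KQ^\vee$. Both claims follow.

(2) The affine root $a=a_i\circ\w$ defines a wall of $\w^{-1}A$ and is positive on this alcove, and $m=m_a(-\rho_k)$.
If $s_i\w\in\What_K$, the wall meets $A_K$.
Then $a=\pm(n-\alpha^\vee)$ with $\alpha>0$ and $0<nd_\alpha<K$, and we apply \eqref{eqn:ineq}.
Otherwise $a$ is a simple coroot or $K-\theta^\vee$.
Then $m$ is as stated, and $s_i\w=\w s_a$ with $s_a(0)\in\{0,K\theta\}$.
\end{proof}

The functions $\Theta_\nu=\sum_{\gamma\in Q^\vee}x^{\beta_{\nu,\gamma}}e^{\nu+K\gamma}$, for $\nu=\w(0)$, $\w\in\What_K$, form a basis of $\Th(y,\tau)$.
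The coordinates of a section in this basis are its Fourier coefficients at these $\nu$.

\begin{lem}
\label{lem:reg}
In this basis the coefficient matrices of $\nabla_h$ and $\calL$ are holomorphic on $\{x\in\C^{r+1}\,|\,|p|<1\}$ away from the divisors $x^a=1$, where $a$ runs over the positive affine roots.
The matrix of $\calL$ has no pole on $x^{\alpha^\vee}=1$.
At $x=0$ the matrix of $D_h$ is that of
\[
2\pi i\,\mathcal C_h=\partial_{z,h}+2\pi i\sum_{\alpha>0}k_\alpha(\alpha,h)\frac{1-s_\alpha}{1-e^{-\alpha}}-2\pi i(\rho_k,h)
\]
on the span of the $e^\nu$, and the matrix of $\delta^{-1}H\delta$ is that of $-4\pi^2\sum_h\mathcal C_h^2$.
\end{lem}

\begin{proof}
We can write $x^{\beta_{\nu,\gamma}}$ as $p^N$ times a monomial of degree $O(|\gamma|)$, with $N=K\gamma^2/2-O(|\gamma|)$.
So $\Theta_\nu$ is holomorphic in $(z,x)$ for $|p|<1$, and equals $e^\nu$ at $x=0$.
For $\alpha>0$ and $z$ near $\h_\R$, \eqref{eqn:Aexp} gives
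\begin{multline}
\zeta_\alpha-\sigma_\alpha s_\alpha=\pi\cot\pi(\alpha,z)\,(1-s_\alpha)-\pi i\,\frac{1+x^{\alpha^\vee}}{1-x^{\alpha^\vee}}\,s_\alpha
\\
-2\pi i\sum_{n\ge1}\sum_\pm\pm e^{\pm n\alpha}\Bigl(\frac{p^n}{1-p^n}-\frac{x^{n\mp\alpha^\vee}}{1-x^{n\mp\alpha^\vee}}\,s_\alpha\Bigr).
\label{eqn:exp}
\end{multline}
Hence $D_h$ preserves the $Q^\vee$-periodic functions which are holomorphic in $(z,x)$ for $z$ near $\h_\R$ and $x$ in the given set.
The same is true of multiplication by $\partial_\tau\log\delta$, and of $\delta^{-1}H\delta$ by Lemma \ref{lem:dunkl}.
Taking Fourier coefficients proves the first claim.
The second holds for $p\neq0$ because $\partial_1\sigma(a,b)$ is regular at $b=0$, and then for $p=0$ by Hartogs' theorem.
For the last claim set $x=0$ in \eqref{eqn:exp}, and note that $\zeta'((\alpha^\vee,y))$ vanishes there.
The span of the $e^\nu$ is stable under $\mathcal C_h$ because $\nabla_h\Theta_\nu$ is a section.
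\end{proof}

\begin{prop}
\label{prop:basis}
The space $\calM$ has a basis $f_{\w}$, $\w\in\What_K$, such that $\eta^{n_k}e_{\xi_{\w}}^{-1}f_{\w}$ is holomorphic for $|x_i|<1$ and
\[
\psi_{\w}:=\ev f_{\w}=e_{\xi_{\w}}(1+O(x)).
\]
The leading coefficient of $f_{\w}$ contains $e^{\w(0)}$.
We have $X^\nu f_{\w}=q^{(\nu,\xi_{\w})}f_{\w}$, and $\omega\cdot f_{\w}=f_{\omega\w}$ for $\omega\in\Omega$.
\end{prop}

\begin{proof}
The $\mathcal C_h$ are Cherednik's trigonometric operators. They are triangular on the $e^\nu$, with joint diagonal entry
$\nu+\frac12\sum_{\alpha>0}\pm k_\alpha\alpha$, where the sign is $+$ exactly when $(\nu,\alpha)>0$ \cite[Section 2]{O3}.
This is the sign of $\alpha$ on $\nu-A$.
So for $\w=t(\nu)w\in\What_K$ the diagonal entry is $\nu-w\rho_k=\xi_{\w}$.
The corresponding joint eigenvector tends to $e^\nu$ as $k\to0$, so it does not vanish at $z=0$.

By Lemmas \ref{lem:flat} and \ref{lem:reg}, horizontality is an integrable system $x_i\partial_{x_i}\mathbf c=B_i(x)\mathbf c$ with $B_i$ holomorphic on the unit polydisc.
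Its exponents are those of the monomials $p^{-n_k/24}e_{\xi_{\w}}$. No two of them differ by an integer vector, by \eqref{eqn:distinct}.
The Frobenius method gives the basis.
The joint eigenvalues of the $X^\nu$ are distinct, so $\ev$ is injective.
Finally $\omega$ permutes the $x_i$, so $\omega\cdot\psi_{\w}=e_{\omega\xi_{\w}}(1+O(x))$, which must be $\psi_{\omega\w}$.
\end{proof}

\subsection{Lifting the affine Jack polynomials}

\begin{prop}
\label{prop:lift}
\begin{itemize}
\item[]
\item[(1)] For $\lambda\in P^+_K$ there is $f_\lambda\in\calM$ of the form $\varpi(y)\Phi_\lambda$, where $\Phi_\lambda$ is holomorphic near $y=0$ and $\Phi_\lambda(z,0,\tau)=J_\lambda(z,\tau)$.
For fixed $\tau$, these conditions and the equations $\nabla_hf_\lambda=0$ determine $\Phi_\lambda$.
It is invariant under the action of $W$ on $(z,y)$, and $p^{-E_\lambda}\Phi_\lambda$ is holomorphic at $(y,p)=(0,0)$.
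\item[(2)] $f_\lambda$ lies in the span of the $f_{\w}$ with $\w\in\What_K(\lambda)$.
\end{itemize}
\end{prop}

\begin{proof}
(1) Put $\nabla'_h=\kappa^{-1}\varpi^{-1}\nabla_h\varpi$. Since $\sigma(a,b)=b^{-1}+O(1)$,
\[
\nabla'_h=\partial_{y,h}-\sum_{\alpha>0}\ell_\alpha\frac{(\alpha^\vee,h)}{(\alpha^\vee,y)}(1-s_\alpha)+\text{terms regular at }y=0 .
\]
The radial operator $\mathcal E=\sum_h(y,h)\nabla'_h$ is therefore regular:
\[
\mathcal E=\sum_h(y,h)\partial_{y,h}-\mathcal A_0-\mathcal A_1-\cdots,\qquad \mathcal A_0=\sum_{\alpha>0}\ell_\alpha(1-s_\alpha),
\]
with $\mathcal A_n$ homogeneous of degree $n$ in $y$.
For small $k$ the element $n-\mathcal A_0$ is invertible in $\C[W]$ for all $n\ge1$.
So $\mathcal E\Phi=0$ determines the homogeneous parts of $\Phi$ from $\Phi^{(0)}$ by
\begin{equation}
(n-\mathcal A_0)\Phi^{(n)}=\mathcal A_1\Phi^{(n-1)}+\dots+\mathcal A_n\Phi^{(0)} .
\label{eqn:rec}
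\end{equation}
This proves uniqueness, and hence $W$-invariance.

In the basis $\Theta_\nu$ the equation $\mathcal E\Phi=0$ is a finite system of the same form.
Its coefficients are holomorphic near $y=0$, $|p|<1$.
Since $\mathcal A_0J_\lambda=0$, the majorant method gives a solution $\Phi_\lambda$ with initial value $J_\lambda$, and $p^{-E_\lambda}\Phi_\lambda$ is holomorphic in $(y,p)$.

Flatness gives $(\mathcal E+1)\nabla'_h\Phi_\lambda=0$.
As $J_\lambda$ is $W$-invariant, $\nabla'_h\Phi_\lambda$ is a sum of homogeneous rational functions of $y$ of degrees $\ge0$.
A lowest nonzero term, of degree $n$, would be annihilated by $n+1-\mathcal A_0$. Hence $\nabla'_h\Phi_\lambda=0$.
Likewise $\calL\Phi_\lambda$ is holomorphic and is annihilated by $\mathcal E$.
Its value at $y=0$ is $\Mhat J_\lambda=0$, so it vanishes.

(2) Call a function admissible if it is $p^{E_\lambda}$ times a series in the monomials $p^ne^\nu$ with $n\geq0$ and $w\nu\le\lambda+n\theta$ for all $w\in W$. The coefficients may depend on $y$.
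The function $J_\lambda$ is admissible.
Admissibility is preserved by $W$, by the divided differences $\cot\pi(\alpha,z)(1-s_\alpha)$, and by multiplication by $p$ and by $p^ne^{\pm n\alpha}$.
By \eqref{eqn:exp} and \eqref{eqn:rec}, $\Phi_\lambda$ is admissible.
The equations in $y$ depend holomorphically on $p$ at $p=0$, so $f_\lambda$ remains admissible when continued in $y$.

Suppose that $f_{\w}$, with $\w\in\What_K(\mu)$, occurs in $f_\lambda$.
Then it is obtained from $f_\lambda$ by applying a polynomial in the $X^\nu$, so it is admissible.
It contains $p^{E_\mu}e^{\w(0)}$. Hence $E_\mu=E_\lambda+n$ with $n\in\Z_{\geq0}$ and $\mu\le\lambda+n\theta$.
By \eqref{eqn:gap} this forces $\mu=\lambda$.
\end{proof}

\section{Modular transformation}
\label{sec:modular}

\subsection{Monodromy}

We compute the monodromy by reduction to rank one, in the manner of \cite{HO}.
Fix $i$ and put $\epsilon=(\alpha_i^\vee,u)-\tau a_i(v)$.
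This is a linear function of $(y,\tau)$, and $x_i=e^{-2\pi i\epsilon}$.
We have $\Im\epsilon<0$ on $U$, and $s_i$ sends $\epsilon$ to $-\epsilon$.
Over the open face between $A$ and $s_iA$ the function $\epsilon$ is real, and the only singularities are at $\epsilon\in\Z$.

For $f\in\calM$, continue $f$ to $v\in s_iA$ through the interval $-1<\epsilon<0$, and then apply $s_i\in\What$.
Denote the result by $T_if\in\calM$.
The same construction with the interval $0<\epsilon<1$ gives $T_i^{-1}$.

\begin{prop}
\label{prop:wall}
Let $\w\in\What_K$ and $m=m_i(\xi_{\w})$. If $s_i\w\in\What_K$, then
\[
T_if_{\w}=\bigl(e^{\pi i\ell_i}-C_i(m)\bigr)f_{\w}+C_i(-m)\frac{c_i(-m)}{c_i(m)}\,f_{s_i\w}.
\]
Otherwise $T_if_{\w}=e^{\pi i\ell_i}f_{\w}$.
Moreover $T_if_\lambda=e^{\pi i\ell_i}f_\lambda$ for $i\ge1$.
\end{prop}

\begin{proof}
Write $\ell=\ell_i$ and $\xi=\xi_{\w}$.

\noindent{\it Step 1}:
After a translation in $\What$, the divisor $\epsilon=0$ becomes $(\alpha^\vee,y)=0$ with $\alpha=\alpha_i$.
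On a generic line perpendicular to it the equation is $\epsilon\,\partial_\epsilon f=(-\ell s_\alpha+O(\epsilon))f$.
Since $0<2\ell<1$, every solution is $\epsilon^{-\ell}f_++\epsilon^\ell f_-$.
Here $f_\pm$ is holomorphic and is determined by its value at $\epsilon=0$, which lies in the $\pm1$ eigenspace of $s_\alpha$.
It follows that $s_i\cdot f_\pm=\pm f_\pm$.
Our path leads from $\epsilon$ to $e^{-\pi i}\epsilon$, so
\begin{equation}
(T_i-e^{\pi i\ell})(T_i+e^{-\pi i\ell})=0 .
\label{eqn:hecke}
\end{equation}
The same computation applied to $\varpi\Phi_\lambda$ proves the last assertion.

\noindent{\it Step 2}:
The weights $\nu$ with $(\nu,\alpha_i^\vee)=1$ generate $P$. For such $\nu$ the operator $X^\nu$ shifts $\epsilon$ by $1$, so
\[
T_iX^\nu=(s_iX^\nu s_i)\,T_i^{-1}.
\]
The operator $s_iX^\nu s_i$ acts on $f_{\w'}$ by $q^{(\nu,s_i\xi_{\w'})}$, and $T_i-T_i^{-1}$ is a scalar by \eqref{eqn:hecke}.
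So if $f_{\w'}$ with $\w'\ne\w$ occurs in $T_if_{\w}$, then $\xi_{\w'}\equiv s_i\xi$ modulo $\kappa Q^\vee$.
For small $k$ this implies $\w'(0)\equiv s_i\w(0)$ modulo $KQ^\vee$.
By Lemma \ref{lem:alcove}, it follows that $s_i\w\in\What_K$ and $\w'=s_i\w$.

\noindent{\it Step 3}:
To find the remaining coefficients, apply $\ev$ and take the path of continuation close to the $x_i$-axis.
By Lemma \ref{lem:reg}, $e_\xi^{-1}\psi_{\w}$ remains holomorphic in the other variables along this path, so we may restrict it to the axis.
By \eqref{eqn:dual} and \eqref{eqn:Azeta} the restriction $g(x)$, where $x=x_i$, satisfies
\[
\bigl((x\partial_x)^2-m\,x\partial_x\bigr)g=\ell(\ell+1)\frac{x}{(1-x)^2}\,g,\qquad g(0)=1 .
\]
Hence $g=(1-x)^{-\ell}\,{}_2F_1(-\ell,-\ell-m;1-m;x)$. Put $G_m(\epsilon)=e^{\pi im\epsilon}g$.
Since $e_{s_i\xi}=e^{-2\pi im\epsilon}e_\xi$, the coefficients we want are those which express the continuation of $G_m(\epsilon)$ through $G_m(-\epsilon)$ and $G_{-m}(-\epsilon)$.
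On our path $-x=e^{-\pi i}x$. Gauss' connection formula between $x=0$ and $x=\infty$ gives
\[
G_m(\epsilon)=-e^{-\pi im}\frac{\sin\pi\ell}{\sin\pi m}\,G_m(-\epsilon)+\frac{\Gamma(1-m)\Gamma(-m)}{\Gamma(1-m+\ell)\Gamma(-m-\ell)}\,G_{-m}(-\epsilon).
\]
By the reflection formula for $\Gamma$, these are the stated coefficients.
\end{proof}

We now remove the Gamma functions by rescaling the basis.
Let $\chi_\alpha(m)$ be either $c_\alpha(m)$ or $C_\alpha(-m)$.
On $0<|m|<1$ both are finite and vanish exactly at $\ell_\alpha$ and $\ell_\alpha-1$.
For $\w\in\What_K$, the affine roots which are positive on $A$ and negative on $\w^{-1}A$ have the form $n-\alpha^\vee$ with $\alpha>0$ and $0<nd_\alpha<K$.
Taking the product over these roots, put
\[
b_\chi(\w)=\prod\frac{\chi_\alpha(-m_{\alpha,n})}{\chi_\alpha(m_{\alpha,n})}\ne0 .
\]

\begin{lem}
\label{lem:b}
\begin{itemize}
\item[]
\item[(1)] $b_\chi(\omega\w)=b_\chi(\w)$ for $\omega\in\Omega$.
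If $\w,s_i\w\in\What_K$ and $m=m_i(\xi_{\w})$, then $b_\chi(s_i\w)\chi_i(m)=b_\chi(\w)\chi_i(-m)$.
\item[(2)] For $\lambda\in P^+_K$ and $\w\in W\,t(-\lambda^*)$,
\[
\prod_{\alpha>0}\frac{\chi_\alpha((\xi_{\w},\alpha)/\kappa)}{\chi_\alpha(-m_{\alpha,0})}\
\prodl{\lambda}\frac{\chi_\alpha(-m_{\alpha,n})}{\chi_\alpha(m_{\alpha,n+1})}
=\begin{cases}b_\chi(\w),&\w\in\What_K,\\ 0,&\w\notin\What_K.\end{cases}
\]
\end{itemize}
\end{lem}

\begin{proof}
(1) The set of roots is the same for $\omega\w$ as for $\w$. For $s_i\w$ it changes by the single root $\pm a_i\circ\w$.

(2) The second product is unchanged by $\lambda\mapsto\lambda^*$, so we may take $\w=w\,t(-\lambda)$.
Then $\xi_{\w}=-w(\lambda+\rho_k)$ and $\w^{-1}A=\lambda+w^{-1}A$.
Fix $\alpha>0$ and put $l=(\lambda,\alpha^\vee)$.
The numerator of the first product contains $\chi_\alpha(-m_{\alpha,l})$ if $w\alpha>0$, and $\chi_\alpha(m_{\alpha,l})$ if $w\alpha<0$.
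For $\w\in\What_K$, the index in $b_\chi(\w)$ runs over $1\le n\le l$ in the first case, and over $1\le n\le l-1$ (with $l\geq1$) in the second.
This proves the equality root by root.

If $\w\notin\What_K$, a wall of $A_K$ through $\lambda$ separates $\w^{-1}A$ from $A_K$.
So either $l=0$ and $w\alpha<0$ for a simple root $\alpha$, or $l=K$ and $w\alpha>0$ for $\alpha=\theta$.
The corresponding factor is $\chi_\alpha(\ell_\alpha)$ or $\chi_\alpha(\ell_\alpha-1)$, which is zero.
\end{proof}

Write $b$ for $b_\chi$ when $\chi_\alpha(m)=c_\alpha(m)$, and $b'$ when $\chi_\alpha(m)=C_\alpha(-m)$.
For a function $\varphi$ on $\What_K$ put
\[
\iota(\varphi)=\sum_{\w\in\What_K}\varphi(\w)\,b(\w)\,f_{\w}.
\]
By Proposition \ref{prop:wall} and Lemma \ref{lem:b}(1), we have $T_i\,\iota(\varphi)=\iota(\varphi')$ with
\begin{equation}
\varphi'(\w)=e^{\pi i\ell_i}\varphi(\w)+C_i(m_i(\xi_{\w}))\bigl(\varphi(s_i\w)-\varphi(\w)\bigr).
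\label{eqn:Tphi}
\end{equation}
The second term is zero if $s_i\w\notin\What_K$.
Regard $F\in\C[P]$ as the function $\w\mapsto F[\xi_{\w}]$. Comparison with \eqref{eqn:DL} gives
\begin{equation}
T_i\,\iota(F)=\iota(\mathbf T_iF),\qquad \omega\cdot\iota(F)=\iota(\omega F).
\label{eqn:inter}
\end{equation}
Define
\begin{equation}
\begin{gathered}
g^+_\lambda=\prodl{\lambda}\frac{\Gamma(1-m_{\alpha,n})\,\Gamma(m_{\alpha,n+1}-\ell_\alpha)}{\Gamma(1-m_{\alpha,n}-\ell_\alpha)\,\Gamma(m_{\alpha,n+1})},
\qquad
g^-_\lambda=\prodl{\lambda}\frac{\Gamma(m_{\alpha,n})\,\Gamma(1-m_{\alpha,n+1}+\ell_\alpha)}{\Gamma(m_{\alpha,n}+\ell_\alpha)\,\Gamma(1-m_{\alpha,n+1})},
\\
\Delta_\lambda=g^+_\lambda g^-_\lambda=\prodl{\lambda}\frac{C_\alpha(m_{\alpha,n})}{C_\alpha(-m_{\alpha,n+1})},
\qquad Z=\sum_{\lambda\in P^+_K}\Delta_\lambda .
\end{gathered}
\label{eqn:g}
\end{equation}
Note that $g^\pm_{\lambda^*}=g^\pm_\lambda$ and $g^\pm_0=1$.

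\begin{prop}
\label{prop:iota}
For $F\in\C[P]^W$ we have $\iota(F)=\sum_{\lambda\in P^+_K}F[\lambda+\rho_k]\,g^+_\lambda f_\lambda$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:lift}, $f_\lambda=\iota(\varphi)$ with $\varphi$ supported on $\What_K(\lambda)$.
This set corresponds to the alcoves in $A_K$ with vertex $\lambda^*$.
By convexity it is connected under left multiplication by $s_1,\dots,s_r$.
Since $T_if_\lambda=e^{\pi i\ell_i}f_\lambda$ for $i\geq1$, formula \eqref{eqn:Tphi} and Lemma \ref{lem:alcove}(2) show that $\varphi$ is a constant $\varphi_0$ on it.

Apply $\ev$ and take the leading coefficient in $p$.
For $\psi_{\w}$ it is $\phi_{\xi_{\w}}$, by \eqref{eqn:dual}.
For $\ev f_\lambda$ it is $\varpi(y)(\mathcal P_\lambda(0)+O(y))$.
Lemma \ref{lem:b}(2) and Theorem \ref{thm:opdam} now give
\[
\mathcal P_\lambda(0)=\varphi_0\prodl{\lambda}\frac{c_\alpha(-m_{\alpha,n})}{c_\alpha(m_{\alpha,n+1})}.
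\]
By \eqref{eqn:eval} and the identity $c_\alpha(-m)\,m/(m+\ell_\alpha)=\Gamma(1-m)/\Gamma(1-m-\ell_\alpha)$, we get $\varphi_0=1/g^+_\lambda$.
\end{proof}

The next lemma is a case of the discrete orthogonality relations (cf.\ \cite{C3,DE}). We prove it in the generality needed here.

\begin{lem}
\label{lem:orth}
$\sum_{\lambda\in P^+_K}M_{\mu\lambda}\Delta_\lambda=Z\,\delta_{\mu,0}$.
\end{lem}

\begin{proof}
Let $I(F)=\sum_{\w\in\What_K}b'(\w)F[\xi_{\w}]$.
Lemmas \ref{lem:alcove}(2) and \ref{lem:b}(1) give $I(\mathbf T_iF)=e^{\pi i\ell_i}I(F)$ and $I(\omega F)=I(F)$.
So $I$ is a joint eigenfunctional of the $\mathbf Y^\nu$, with the same eigenvalues as the polynomial $P_0=1$.
By Theorem \ref{thm:mac} and \eqref{eqn:distinct}, $I(P_\mu)=0$ for $\mu\ne0$.

The sum $\sum_{w\in W}\prod_{\alpha>0}C_\alpha(-(w\xi,\alpha)/\kappa)$ is independent of $\xi$ \cite{M1}.
By Lemma \ref{lem:b}(2), the sum of $b'$ over $\What_K(\lambda)$ is therefore a constant times $\Delta_\lambda$.
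Taking $\lambda=0$ shows that the constant is $1$.
Thus $I(P_\mu)=\sum_\lambda\Delta_\lambda P_\mu[\lambda+\rho_k]$, and it remains to replace $\lambda$ by $\lambda^*$.
\end{proof}

\subsection{$S$ transformation}

The matrix $S$ does not depend on $\tau$, so we fix $\tau=i$.
The convex domain $U'=\{y=u-iv\,|\,u\in-A\}$ meets no singular divisor.
Continuing from $u\in-A$, $v\in A$, we identify $\calM$ with the space of sections on $U'$ annihilated by all $\nabla_h$.
The translations $t(\nu)$ preserve $U'$, so they define a representation $\nu\mapsto Y^\nu$ of $P$ on $\calM$.

\begin{lem}
\label{lem:Y}
$Y^\nu\iota(F)=\iota(\mathbf Y^\nu F)$ for $\nu\in P$ and $F\in\C[P]$.
\end{lem}

\begin{proof}
It is enough to treat dominant $\nu$.
A reduced expression $t(\nu)=\omega s_{i_l}\cdots s_{i_1}$ gives a minimal gallery $A,\ s_{i_1}A,\ s_{i_1}s_{i_2}A,\dots,A-\nu$.
Its $n$-th wall is defined by the root $a_{i_n}\circ s_{i_{n-1}}\cdots s_{i_1}=\alpha^\vee+n'$.
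This root is positive on $A$ and negative on $A-\nu$, so $\alpha>0$.
Hence $-1<(\alpha^\vee,u)<0$ on $U'$.
Continuation along the gallery inside $U'$ therefore crosses each wall through the interval used to define $T_{i_n}$.
This gives $Y^\nu=\omega T_{i_l}\cdots T_{i_1}$, and we apply \eqref{eqn:inter}.
\end{proof}

\begin{lem}
\label{lem:S}
For $F\in\C[P]^W$, the vector $\sum_\lambda S_{\mu\lambda}f_{\lambda^*}$ is an eigenvector of $F(Y)$ with eigenvalue $F[-\mu-\rho_k]$.
\end{lem}

\begin{proof}
The map $y\mapsto iy$ sends $(u,v)$ to $(v,-u)$. So for $f\in\calM$ we can define on $U'$
\[
\tilde f(z,y)=e^{-\pi[Kz^2+2(z,y)+y^2/\kappa]}f(iz,iy,i).
\]
At $\tau=i$, \eqref{eqn:Amod} reads $i\zeta(ia)=\zeta(a)+2\pi a$ and $i\sigma(ia,ib)=e^{2\pi ab}\sigma(a,b)$.
Substituting these, and using $\sum_{\alpha>0}k_\alpha(\alpha,h)(\alpha,z)=(\kappa-K)(h,z)$, we get
\[
\nabla_h\tilde f=i\,\widetilde{\nabla_hf}=0,\qquad t(\nu)\cdot\tilde f=\widetilde{X^{-\nu}f}.
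\]
By Proposition \ref{prop:lift}(2), $F(X^{-1})f_\mu=F[-\mu-\rho_k]f_\mu$. So $\tilde f_\mu$ is an eigenvector with the stated eigenvalue.

Near $y=0$, and up to a nonzero constant, $\tilde f_\mu$ is $\varpi(y)$ times a holomorphic function.
By \eqref{eqn:Sdef} the value of this function at $y=0$ is
\[
e^{-\pi Kz^2}J_\mu(iz,i)=\sum_\lambda S_{\mu\lambda}J_{\lambda^*}(z,i).
\]
By the uniqueness in Proposition \ref{prop:lift}(1), $\tilde f_\mu$ is a nonzero multiple of $\sum_\lambda S_{\mu\lambda}f_{\lambda^*}$.
\end{proof}

\subsection{Affine Jack polynomials}

We come to the main theorem, in which $k$ is no longer assumed small or real.

\begin{thm}
\label{thm:main}
Let $R$ be any reduced irreducible root system, $K\ge1$, and $\Re k_\alpha>0$ for all $\alpha$.
\begin{itemize}
\item[(1)] $J_\lambda(z,\tau+1)=e^{2\pi iE_\lambda}J_\lambda(z,\tau)$.
\item[(2)] With $g^\pm_\lambda$ and $Z$ as in \eqref{eqn:g}, we have $Z\neq0$ and
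\[
J_\mu\Bigl(\frac z\tau,-\frac1\tau\Bigr)=\Bigl(\frac\tau i\Bigr)^je^{\pi iKz^2/\tau}
\sum_{\lambda\in P^+_K}\frac{g^-_\mu\,g^+_\lambda}{\sqrt Z}\,\frac{P_\mu(q^{-\lambda-\rho_k})}{P_\mu(q^{\rho_k})}\,J_\lambda(z,\tau),
\]
where $\sqrt Z$ is the branch which is positive for real $k$.
\end{itemize}
Both formulas extend meromorphically to all $k$ with $\kappa\ne0$.
\end{thm}

\begin{proof}
(1) is clear from the definition.

(2) First let $k$ be small and positive.
The vectors in Lemma \ref{lem:S} form a basis of the span of the $f_\lambda$, and their joint eigenvalues are distinct by \eqref{eqn:distinct}.
By Proposition \ref{prop:iota},
\[
\iota(P_\mu)=P_\mu[\rho_k]\sum_\lambda M_{\mu\lambda}\,g^+_\lambda f_{\lambda^*}.
\]
This vector lies in the same span, and it is nonzero because $M_{\mu0}=1$.
By Lemma \ref{lem:Y} and Theorem \ref{thm:mac} it has the eigenvalues $F[-\mu-\rho_k]$. Hence
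\[
S_{\mu\lambda}=S_{\mu0}\,M_{\mu\lambda}\,g^+_\lambda .
\]
In particular $M$ is invertible and all $S_{\mu0}$ are nonzero.

The relation $(S^2)_{\mu0}=\delta_{\mu,0}$ now reads $\sum_\lambda M_{\mu\lambda}\,g^+_\lambda S_{\lambda0}=\delta_{\mu,0}/S_{00}$.
Comparison with Lemma \ref{lem:orth} gives $g^+_\lambda S_{\lambda0}=\Delta_\lambda/(ZS_{00})$. Therefore
\begin{equation}
ZS_{00}^2=1,\qquad S_{\mu\lambda}=S_{00}\,g^-_\mu\,M_{\mu\lambda}\,g^+_\lambda .
\label{eqn:final}
\end{equation}

All terms in \eqref{eqn:final} are meromorphic in $k$ on the connected set $\kappa\ne0$.
The identities hold on an open set of real $k$, so they hold identically.
For $\Re k>0$, by \eqref{eqn:ineq}, every argument of $\Gamma$ in \eqref{eqn:g} has the form $x/\kappa$ with $0<\Re x<\Re\kappa$, and so is not an integer.
Thus all terms are holomorphic there, and $Z\ne0$.

It remains to fix the sign of $S_{00}$.
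At $k=0$ we have $J_\lambda=p^{\lambda^2/2K}\hat m_\lambda$, and Poisson summation gives $S_{00}=|P/KQ^\vee|^{-1/2}>0$.
Since $Z>0$ for $k>0$, continuity shows that $S_{00}>0$ for all $k>0$.
\end{proof}

\subsection{Relation to earlier work}
\label{subsec:relation}

For $\mathfrak{sl}_2$ and $\lambda=n\alpha/2$, the constants $g_{m,K,k}$ of \cite{H} are related to ours by
\[
g^+_\lambda=\frac{g_{k,K,k}}{g_{k+n,K,k}}\cdot\frac{\sin(\pi(k+n)/\kappa)}{\sin(\pi k/\kappa)} .
\]
There the Gamma functions come from the Selberg integral. Here they come from Gauss' connection formula and Theorem \ref{thm:opdam}.
We do not obtain an integral formula for $J_\lambda$.

A diagonal conjugation turns $S$ into the symmetric matrix $(\Delta_\mu\Delta_\lambda/Z)^{1/2}M_{\mu\lambda}$.
As an algebraic object this matrix is well known.
It appears in \cite{Ki1}, in Cherednik's perfect representations of double affine Hecke algebras \cite{C1,C3}, in the orthogonality relations of van Diejen and Emsiz \cite{DE}, and in refined Chern--Simons theory \cite{AS}.
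Theorem \ref{thm:main} shows that it governs the functions $J_\lambda$ for every $R$ and $k$, and identifies the diagonal conjugation.

The heat operator was related to Dunkl operators by Cherednik \cite{C2}.
Other elliptic connections whose monodromy gives double affine Hecke algebras are studied in \cite{CEE,EM,TY}.
The system $\nabla_hf=\calL f=0$ is of the same Knizhnik--Zamolodchikov--Bernard type.
Its particular feature is that it acts on theta functions and reduces to a scalar heat equation both at $y=0$ and at $z=0$.

\section{Unitarity and special values}
\label{sec:unitary}

\subsection{The invariant inner product}

Put $\gamma(x)=\Gamma(x)/\Gamma(1-x)$ and
\begin{equation}
N_\lambda=\frac{g^-_\lambda}{g^+_\lambda}=\prodl{\lambda}\frac{\gamma(m_{\alpha,n})\,\gamma(m_{\alpha,n+1})}{\gamma(m_{\alpha,n}+\ell_\alpha)\,\gamma(m_{\alpha,n+1}-\ell_\alpha)} .
\label{eqn:norm}
\end{equation}

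\begin{thm}
\label{thm:unitary}
Let $k>0$. The hermitian form on $V_K$ given by $\langle J_\lambda,J_\mu\rangle=N_\lambda\delta_{\lambda,\mu}$ is positive definite, and the projective action of $SL_2(\Z)$ is unitary with respect to it.
Up to a scalar it is the only invariant hermitian form for which the $J_\lambda$ are orthogonal.
\end{thm}

\begin{proof}
By \eqref{eqn:ineq} all arguments in \eqref{eqn:norm} lie in $(0,1)$, so $N_\lambda>0$.
The $E_\lambda$ are real, so $\tau\mapsto\tau+1$ acts unitarily.
By Theorems \ref{thm:mac} and \ref{thm:main}, the matrix $S_{\mu\lambda}N_\lambda$ is symmetric and $\overline{S_{\nu\lambda}}=S_{\nu^*\lambda}$. Hence
\[
\sum_\lambda S_{\mu\lambda}N_\lambda\overline{S_{\nu\lambda}}=(S^2)_{\mu\nu^*}N_\nu=N_\nu\,\delta_{\mu,\nu}.
\]
The ratio of another diagonal invariant form to this one is a diagonal matrix commuting with $S$.
It is scalar because all $S_{0\lambda}$ are nonzero.
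\end{proof}

This proves the unitarity conjectured in \cite{EK}.
As $K\to\infty$ we may replace $\gamma(x)$ by $1/x$, and \eqref{eqn:norm} becomes the norm formula for Jacobi polynomials \cite{O1}.
For positive integers $k_\alpha$ the product telescopes to
\begin{equation}
N_\lambda=\frac{\mathsf N(\lambda+\rho_k)}{\mathsf N(\rho_k)},\qquad
\mathsf N(\xi)=\prod_{\alpha>0}\prod_{n=1}^{k_\alpha-1}\frac{\gamma\bigl(((\xi,\alpha)-nd_\alpha)/\kappa\bigr)}{\gamma\bigl(((\xi,\alpha)+nd_\alpha)/\kappa\bigr)} .
\label{eqn:normint}
\end{equation}
For $\mathfrak{sl}_N$ and integral $k$, an invariant form in which the $J_\lambda$ are orthogonal is constructed in \cite{Ki2}.
Its norms are computed there for $N=2$ and are the subject of a conjecture for general $N$.
By the uniqueness in Theorem \ref{thm:unitary} they are given by \eqref{eqn:normint}, up to a factor independent of $\lambda$ which we do not determine.

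The factor $g^-_\lambda$ is the affine counterpart of the special value \eqref{eqn:eval}.

\begin{cor}
For $k>0$ we have $\displaystyle\lim_{t\to+0}J_\lambda(0,it)/J_0(0,it)=g^-_\lambda$.
\end{cor}

\begin{proof}
Put $z=0$ and $\tau=i/t$ in Theorem \ref{thm:main}.
Since $E_\mu>E_0$ for $\mu\ne0$, the limit is $S_{\lambda0}/S_{00}$.
\end{proof}

\subsection{Examples}

\noindent{\it Example 1}\quad $k=1$.
Here $m_{\alpha,n}+\ell_\alpha=m_{\alpha,n+1}$, so $g^+_\lambda=g^-_\lambda$ is the quantum dimension, and $P_\mu$ is the Weyl character.
We recover the Kac--Peterson formula.

\medskip
\noindent{\it Example 2}\quad $\mathfrak{sl}_2$, $K=2$.
The duplication formula gives $g^+_{\alpha/2}=2^{k/(k+1)}$ and $g^-_{\alpha/2}=2^{1/(k+1)}$, and $Z=4$.
These values agree with the matrix $S^J(2,k)$ in \cite[Section 5]{H}.

\medskip
\noindent{\it Example 3}\quad $G_2$, $K=1$.
Here $P^+_1=\{0,\theta_s\}$. Let $\ell=\ell_{\theta_s}$. The triplication formula gives
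\[
\sqrt Z=2\sin\pi\Bigl(\ell+\frac13\Bigr),\qquad
g^+_{\theta_s}=\frac{2\pi\,3^{6\ell-1/2}\,\Gamma(1-3\ell)}{\Gamma(1-2\ell)\,\Gamma(\frac23-2\ell)\,\Gamma(\frac13+\ell)} .
\]
Thus $S$ depends on the two couplings only through $\ell$.

\appendix
\section{Theta functions}
\label{appendix}

We collect the classical formulas used above. Let $\eta=p^{1/24}\prod_{n\ge1}(1-p^n)$ and
\begin{gather*}
\vartheta(a)=2p^{1/8}\sin\pi a\prod_{n\ge1}(1-p^n)(1-p^ne^{2\pi ia})(1-p^ne^{-2\pi ia}),
\\
\zeta(a)=\frac{\vartheta'(a)}{\vartheta(a)},\qquad
\sigma(a,b)=\frac{\vartheta'(0)\,\vartheta(a+b)}{\vartheta(a)\,\vartheta(b)} .
\end{gather*}
Then $\sigma(a,b)=\sigma(b,a)=-\sigma(-a,-b)$ and $\sigma(a,b)=b^{-1}+\zeta(a)+O(b)$.
The functions $\zeta$ and $\sigma$ have period $1$, and
\[
\vartheta(a+\tau)=-e^{-2\pi ia-\pi i\tau}\vartheta(a),\qquad
\zeta(a+\tau)=\zeta(a)-2\pi i,\qquad
\sigma(a+\tau,b)=e^{-2\pi ib}\sigma(a,b).
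\]
They satisfy
\begin{equation}
\sigma(a,b)\,\sigma(-a,b)=\zeta'(a)-\zeta'(b),\qquad 2\pi i\,\partial_\tau\sigma=\partial_1\partial_2\sigma,
\label{eqn:Aid}
\end{equation}
\begin{equation}
\zeta\Bigl(\frac a\tau\Bigm|-\frac1\tau\Bigr)=\tau\zeta(a|\tau)+2\pi ia,\qquad
\sigma\Bigl(\frac a\tau,\frac b\tau\Bigm|-\frac1\tau\Bigr)=\tau e^{2\pi iab/\tau}\sigma(a,b|\tau).
\label{eqn:Amod}
\end{equation}
Under the same substitution $\eta$ is multiplied by $(\tau/i)^{1/2}$, and $\vartheta/\eta$ by $-ie^{\pi ia^2/\tau}$.
For $|\Im a|<\Im\tau$,
\begin{equation}
\begin{aligned}
\zeta(a)&=\pi\cot\pi a-2\pi i\sum_{n\ge1}\sum_\pm\pm\frac{p^n}{1-p^n}\,e^{\pm2\pi ina},
\\
\sigma(a,b)&=\pi\cot\pi a+\pi\cot\pi b-2\pi i\sum_{n\ge1}\sum_\pm\pm\frac{p^ne^{\pm2\pi ib}}{1-p^ne^{\pm2\pi ib}}\,e^{\pm2\pi ina}.
\end{aligned}
\label{eqn:Aexp}
\end{equation}
Finally,
\begin{equation}
\zeta'(a)=4\pi^2\sum_{n\in\Z}\frac{p^ne^{2\pi ia}}{(1-p^ne^{2\pi ia})^2}.
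\label{eqn:Azeta}
\end{equation}

\end{document}
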